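\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{redthm}{Reduced Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\md}{\operatorname{mod}}

\begin{document}

\title[Topological invariance of wild attractors]{The topological invariance of wild attractors for analytic unimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For real analytic unimodal maps with a given even critical order, we prove that the existence of a wild attractor depends only on the topological conjugacy class. No condition is imposed on the combinatorics. We also show that the conjugacy between two such attractors is $C^{1+\alpha}$ at the critical point and that they have the same Hausdorff dimension.
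\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether the existence of a wild attractor can be read off from the combinatorics of an interval map. For an even integer $d\ge2$, let $\cA_d$ be the class of real analytic maps $f:[0,1]\to[0,1]$ such that $f(0)=f(1)=0$, $f$ has exactly one critical point $c$, this point has order $d$, and all periodic points are hyperbolic repelling. We say that $f$ has a \emph{wild attractor} if it is at most finitely renormalizable, $\omega(c)$ is a Cantor set, and $\{x:\omega(x)=\omega(c)\}$ has positive Lebesgue measure. For such a map the metric and topological attractors of Milnor \cite{Mi} are different.

Wild attractors do not exist when $d=2$, see \cite{Ly,Sh}. They exist for the Fibonacci combinatorics when $d$ is large \cite{BKNS}, and further families of large order were given in \cite{B,AC}. By a computer assisted result of Dudko and Gaidashev \cite{DG}, the Fibonacci map has a wild attractor for the order $5.1$ and has none for the order $3.8$. So both the combinatorics and the critical order matter. We prove that in $\cA_d$ nothing else does.

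\begin{mainthm}
Let $f,g\in\cA_d$ be topologically conjugate. If $f$ has a wild attractor, then so does $g$.
\end{mainthm}

In particular, $f\in\cA_d$ has a wild attractor if and only if the polynomial $a(1-(2x-1)^d)$ with the same kneading sequence has one.

The closest earlier result is due to Moreira and Smania \cite{MS}, who proved this invariance for Fibonacci maps of even order. They combined Smania's hyperbolicity theorem for the Fibonacci renormalization \cite{Sm} with a stability theorem for perturbations of a homogeneous random walk. For general combinatorics there is no periodic point of renormalization, the scaling factors and central cascades may be unbounded, and the walk is not homogeneous. To our knowledge, no invariance theorem was known in this generality. The same is true of the following universality property.

\begin{thm}\label{thm:univ}
Let $f,g\in\cA_d$ be conjugate by $H$, and suppose that $f$ has a wild attractor. Then there are $a\ne0$ and $\alpha>0$ such that
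$$H(x)=H(c)+a(x-c)+O(|x-c|^{1+\alpha})\qquad\text{for }x\in\omega(c).$$
Moreover, the two attractors have the same Hausdorff dimension.
\end{thm}

Our starting point is the idea by which Li and Shen \cite{LS} bounded the topological complexity of Cantor attractors. Near a wild attractor the ``empty space'' of a nice interval must tend to zero, whereas a very small child makes it grow. We sum this effect along the nest of last children. The result is a positive density of levels with bounded geometry, a property that survives quasiconformal deformation. In \S\ref{sec:nice} the Main Theorem is reduced to a statement about such deformations. The use of complex methods is the reason for assuming analyticity and an even integer order. We make no claim for other orders.

\section{Nice intervals and box mappings}\label{sec:nice}

The case $d=2$ is empty, and we may replace $f$ and $g$ by their last renormalizations. So from now on $d\ge4$, and $f\in\cA_d$ is non-renormalizable with a wild attractor $P=\omega(c)$. By \cite{BL}, $P$ is a minimal set containing $c$.

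\subsection{Notation and terminology}
An open interval $T$ is \emph{nice} if the orbit of $\partial T$ avoids $T$. It is \emph{symmetric} if $c\in T$ and $f(\partial T)$ is one point. A \emph{pull back} of $T$ is a component of $f^{-k}(T)$, $k\ge0$. We call it a \emph{copy} of $T$ if $f^k$ maps it diffeomorphically onto $T$.

Let $T$ be symmetric and nice. Its pull backs are nested or disjoint. The maximal ones, including $T$, are the \emph{landing domains}; they are copies of $T$. The maximal ones strictly inside $T$ are the \emph{return domains}, and $T^1$ is the one containing $c$. A landing or return domain is \emph{marked} if it meets $P$. An interval $J$ is \emph{$\tau$-well inside} $T$ if both components of $T\setminus J$ have length at least $\tau|J|$. We call $T$ \emph{$\tau$-nice} if all its return domains are $\tau$-well inside it.

A pull back $J\ni c$ of $T$ by $f^s$ is a \emph{child} of $T$ if $f^{s-1}$ maps a neighborhood of $f(J)$ diffeomorphically onto $T$. The children decrease strictly with the transition time $s$, and the first is $T^1$. There are finitely many \cite{BL}. Since $f$ is non-renormalizable, there are at least two children and at least two marked return domains. We write $\Gamma T$ for the last child.

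If a copy of $T$ meets $P$, then pulling it back along the first entry of $c$ gives a child of $T$. Also,
\begin{equation}\label{eq:mono}
T\supset T'\quad\Longrightarrow\quad\Gamma T\supset\Gamma T'.
\end{equation}
Indeed, if $\Gamma T$ has transition time $s$, then the landing domain of $T'$ containing $f^s(c)$ pulls back to a child of $T'$ inside $\Gamma T$.

\subsection{Box mappings}
A \emph{real box mapping} is a real-symmetric holomorphic map $F:U\to V_0$ of the following kind. The range $V_0$ is a real-symmetric Jordan disk, and $U$ is a finite union of real-symmetric Jordan disks with disjoint closures in $V_0$. One of these is mapped onto $V_0$ with degree $d$ and a single critical point $c$. The others are mapped onto $V_0$ univalently. Let $K(F)=\bigcap_kF^{-k}(V_0)$. The components of the sets $F^{-k}(V_0)$ are the \emph{puzzle pieces}. We use the terms above for puzzle pieces too.

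The next proposition collects known results.

\begin{prop}\label{prop:box}
Let $g\in\cA_d$ be conjugate to $f$ by $H$. There is an arbitrarily small symmetric nice interval $I_0$ such that the first return maps of $f$ to $I_0$ and of $g$ to $H(I_0)$, restricted to the marked return domains, extend to real box mappings $F:U\to V_0$ and $G$ with the following properties.
\begin{enumerate}
\item[(i)] $F$ and $G$ are conjugate by a real-symmetric quasiconformal map $h$, and $h=H$ on $P\cap I_0$.
\item[(ii)] $K(F)$ carries no measurable invariant line field.
\item[(iii)] There are $\delta>0$ and puzzle pieces $V_0=Q_0\supset Q_1\supset\cdots$, each a child of the preceding one, such that $\md(Q_k\setminus\overline W)\ge\delta$ for every return domain $W$ of $Q_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p$ be the real unicritical polynomial of degree $d$ with the same kneading sequence. By \cite[Theorem 1.1]{CST}, the return maps of $f$, $g$, $p$ to corresponding small intervals, restricted to marked domains, extend to box mappings. By \cite[Theorem 1.4]{KS}, see also \cite{CDKS}, these have no invariant line fields and are quasiconformally conjugate. The conjugacies are obtained by pulling back maps given on the complement of the domain. We take those maps real-symmetric, and we may require them to agree with the real conjugacies at finitely many given points.

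The favorite nest of Yoccoz puzzle pieces of $p$ satisfies (iii) from some level on \cite[Lemma 2.2 and Proposition 2.4]{AKLS}. Yoccoz pieces shrink to points \cite[Theorem 1.1]{KS}. So for a deep piece $Q$ of that nest, the marked return branches of $Q$ are iterates of the box mapping of $p$. Transport them to $f$ and $g$ by conjugacies that agree with the real ones at the two real points of $\partial Q$.
\end{proof}

Let $\mu$ be the Beltrami coefficient of $h$, extended by zero outside $V_0$. It is $F$-invariant, and by (ii) it vanishes a.e.\ on $K(F)$. Fix $\lambda_0>1$ with $\lambda_0\|\mu\|_\infty<1$. For $|\lambda|<\lambda_0$, let $h_\lambda(z)=z+O(1/z)$ have Beltrami coefficient $\lambda\mu$. For $t\in[0,1]$, the map $F_t=h_tFh_t^{-1}$ is a real box mapping, and $F_1$ is conformally conjugate to $G$.

\begin{redthm}
The set $K(F_1)\cap\R$ has positive Lebesgue measure.
\end{redthm}

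\begin{proof}[Proof of the Main Theorem]
For almost every $x$, the $\omega$-limit set of $x$ under $g$ is either the $\omega$-limit set of the critical point or a cycle of intervals containing that point in its interior \cite{BL,SV}. If $I_0$ is small, the second case is impossible for $x\in K(G)$, whose orbit avoids an open subinterval of $H(I_0)$. Since $K(G)\cap\R$ has positive measure, $g$ has a wild attractor.
\end{proof}

\subsection{Idea of the proof}
In \S\ref{sec:real} we use empty space to find puzzle pieces $V_n$ with bounded geometry and size at least $e^{-Cn}$. In \S\ref{sec:qd} we show that near $V_n$ the deformation changes ratios of lengths at a rate $O(\theta^n)$, where $\theta<1$. We push quadratic differentials forward, as in Thurston's contraction argument; compare also the inflexibility theorem of McMullen \cite{Mc}. The cancellation comes from the rotational symmetry at $c$, and it needs $d>2$.

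Small errors cannot simply be added along an orbit, because a typical orbit may visit level $n$ exponentially many times. In \S\ref{sec:proof} we show that the probability of being attracted has only polynomial total variation during these visits. This is a version of the principle that the sensitivity of a Markov chain to relative errors is governed by its number of states \cite{O}.

\section{Real bounds}\label{sec:real}

From now on all dynamical notions refer to $F_t$, and $P$ is its postcritical set. We usually omit $t$ and identify objects that correspond under $h_t$. The letters $C$ and $\kappa$ denote large and small positive constants. They may depend on $f$ and $g$, but not on $t\in[0,1]$ or on the level. The maps $h_t$ are uniformly quasiconformal, so they are uniformly quasisymmetric and H\"older on the real line. Thus the bounds on lengths that we derive for $f$ from \cite{LS} pass to $F_t$ with other constants. Results of \cite{LS} are numbered as in its arXiv version.

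Since $P\subset\R$, a real inverse branch $\varphi$ of an iterate of $F$ on an interval $T$ extends univalently to $V_0\setminus(\R\setminus T)$. So the Koebe theorem applies. In particular, if $T$ is small and close to $c$, $r\le|T|$ and $\dist(\partial T,P)\ge r$, then on $T$
\begin{equation}\label{eq:koebe}
\Big|\frac{\varphi''(x)}{\varphi'(x)}\Big|\le\frac{C}{r+\dist(x,\partial T)},\qquad
|\varphi'|\le\frac Cr,\qquad
\frac{\sup|\varphi'|}{\inf|\varphi'|}\le C\Big(\frac{|T|}r\Big)^C .
\end{equation}

\subsection{Size of the last child}
Li and Shen attach to each small symmetric nice interval $T$ of $f$ its \emph{empty space} $\xi(T)\in(0,1]$. It is the infimum, over the copies of $T$, of the proportion that corresponds to points of $T$ leaving a fixed neighborhood of $P$ before they return. We need the following facts \cite[Lemmas 3.5, 3.6, 4.1 and Proposition 4.5]{LS}.
\begin{enumerate}
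\item[(E1)] $\xi(T)\to0$ as $|T|\to0$.
\item[(E2)] If $T$ is $\tau$-nice and $J$ is a child of $T$, then
$$\xi(J)\ge\frac{(1-\eps)\,\xi(T)}{\xi(T)+\eps},$$
where $\eps=\eps(\tau)\in(0,1)$, and $\eps(\tau)=O(\tau^{-1/d})$ as $\tau\to\infty$.
\item[(E3)] A child $J\ne T^1$ of $T$ is $\kappa$-well inside $T$ and is $\kappa(|T|/|J|)^\kappa$-nice.
\end{enumerate}

\begin{prop}\label{prop:last}
We have $|\Gamma^kI_0|\ge e^{-Ck}$ for $k\ge1$. Moreover, $|\Gamma T|\ge|T|^C$ for every small symmetric nice interval $T$.
\end{prop}

\begin{proof}
Let $x_k=1/\xi(\Gamma^kI_0)\ge1$ and $r_k=|\Gamma^{k-1}I_0|/|\Gamma^kI_0|$. By (E2) and (E3), for large $k$,
$$x_{k+1}\le C_1(1+\eps_kx_k),\qquad\eps_k\le Cr_k^{-\kappa}.$$
By (E1), $x_{k+1}\ge2C_1$ for large $k$. This forces $\eps_kx_k\ge1$, and hence $x_{k+1}\le Cr_k^{-\kappa}x_k$. Multiplying these inequalities gives $r_1\cdots r_k\le C^k$.

For the second statement, let $k$ be maximal with $T\subset\Gamma^kI_0$. Then $|T|\le e^{-\kappa k}$ by (E3), and $\Gamma T\supset\Gamma^{k+2}I_0$ by \eqref{eq:mono}.
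\end{proof}

\begin{lem}\label{lem:return}
Let $T$ be a small symmetric nice interval with $\nu$ children. Suppose that $A\ge1$ and that $\dist(\partial T,P)$ and $|\Gamma T|$ are at least $e^{-A}|T|$. Then $T$ has at most $\nu$ marked return domains, each of length at least $e^{-C\nu A}|T|$.
\end{lem}

\begin{proof}
The first entries of $c$ into distinct non-central marked return domains give distinct children, all different from $T^1$. This proves the first claim.

By \eqref{eq:koebe}, every marked return domain $W'$ satisfies $\dist(P\cap W',\partial W')\ge e^{-CA}|W'|$. Let $W$ be a non-central one and fix $x\in P\cap W$. For each $W'\ne W$, the numbers $\log|y-x|$, $y\in P\cap W'$, lie in an interval of length $CA$.

Let $C'$ be large. If $\log(|T|/|W|)\ge 10C'\nu A$, we can therefore find $r\ge|W|$ such that $R=e^{C'A}r\le e^{-C'A}|T|$ and no $y\in P$ has $r<|y-x|<R$. Let $F^s(c)$ be the first point of the critical orbit in $[x-r,x+r]$. The return domain $W'$ containing it has length at most $e^{CA}r$. So $W'\ne T^1$, since $T^1\supset\Gamma T$.

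No earlier point of the critical orbit lies in $(x-R,x+R)\subset T$. Hence $F^{s-1}$ maps a neighborhood of $F(c)$ diffeomorphically onto this interval. The pull back of $W'$ containing $c$ is then a child of $T$ of length at most $C(e^{CA}r/R)^{1/d}|T|<e^{-A}|T|$, a contradiction.
\end{proof}

\subsection{Levels with bounded geometry}

\begin{prop}\label{prop:good}
There are $\delta>0$ and puzzle pieces $V_n^+\supset V_n\supset V_n^-\ni c$, $n\ge1$, with the following properties. Write $I_n=V_n\cap\R$. Let $F_n$ be the first return map to $V_n$ restricted to the marked return domains, and let $\cN_n$ be the union of the marked landing domains of $V_n$.
\begin{enumerate}
\item[(i)] $|I_n|\ge e^{-Cn}$.
\item[(ii)] $P\cap V_n^+\subset V_n^-$, and both annuli between the three pieces have modulus at least $\delta$.
\item[(iii)] Each marked return domain of $V_n$ lies in $V_n^-$, and its real trace has length at least $\delta|I_n|$.
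\item[(iv)] $V_{n+1}^+\subset V_n$ and $\cN_{n+1}\cap V_n\subset F_n^{-3}(V_n)$.
\end{enumerate}
\end{prop}

\begin{proof}
The construction of the annuli follows the one used for the enhanced nest in \cite{KSS}. If $\gamma:\Gamma Q\to Q$ is the map of a last child onto its parent, then
\begin{equation}\label{eq:central}
\gamma(P\cap\Gamma Q)\subset Q^1 .
\end{equation}
Otherwise $\gamma(y)$ lies in a non-central return domain for some $y\in P$. The pull back of that domain containing $y$ is then a child of $Q$ or a copy of $Q$ meeting $P$. In both cases we get a child with a larger transition time.

Given $k\ge1$, let $Q$ be the largest piece from Proposition \ref{prop:box}(iii) whose trace lies in $\Gamma^kI_0$. By \eqref{eq:mono}, its trace contains $\Gamma^{k+1}I_0$. Put $B=\Gamma Q$, let $\gamma:B\to Q$ and $\gamma':\Gamma B\to B$ be the corresponding maps, and put $A=\gamma^{-1}(Q^1)$. The modulus between $A$ and $B$ is bounded below.

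We have $B^1=\gamma^{-1}(\cL)$, where $\cL\subsetneq Q^1$ is the landing domain of $B$ containing $\gamma(c)$. The return map $Q^1\to Q$ sends $\cL$ into a return domain of $Q$. So the modulus between $B^1$ and $A$ is also bounded below. By \eqref{eq:central}, the pieces
$$V^+=\Gamma B,\qquad V=\gamma'^{-1}(A),\qquad V^-=\gamma'^{-1}(B^1)$$
satisfy (ii). Since $V^-$ is a child of $B^1$, the trace of $V$ contains $\Gamma^{k+4}I_0$.

Now let $k$ run over the positive multiples of $10$. By Proposition \ref{prop:last}, there is $C_2$ such that $|\Gamma^kI_0|\le C_2|\Gamma^{k+10}I_0|$ for at least half of the first $n$ of them, for every $n$. Keep only these $k$ and enumerate the resulting pieces. Then (i) and (ii) hold, and $|\Gamma I_n|\ge|I_n|/C_2$.

A marked return domain meets $V_n^-$. It cannot contain $V_n^-$, as there are at least two of them, so it lies in $V_n^-$. By the Koebe theorem each child of $I_n$ is then $\kappa$-well inside the preceding one. So $I_n$ has boundedly many children. By (ii), $\dist(\partial I_n,P)\ge\kappa|I_n|$, and Lemma \ref{lem:return} gives (iii).

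Finally, $V_{n+1}^+\subset\Gamma^3V_n\subset((V_n^1)^1)^1$, and the last piece is a pull back of $V_n$ by at least three returns. This gives (iv).
\end{proof}

\subsection{Central cascades}
Let $T_0=I_0$. Given $T_j$, let $\gamma_j$ be the return map on $T_j^1$, put $T_j^{k+1}=(T_j^k)^1$, and let $m=m_j\ge1$ be minimal with $\gamma_j(c)\notin T_j^m$. Put $T_{j+1}=T_j^m$. For large $j$ the following hold.
\begin{enumerate}
\item[(R1)] $T_j^1$ is $\kappa$-well inside $T_j$. Also $\gamma_j=\psi_j\circ F$, where $\psi_j$ maps a neighborhood of $F(T_j^1)$ diffeomorphically onto $T_{j-1}$.
\item[(R2)] The $k$-th child of $T_j$ has length at most $Ce^{-\kappa k}|T_j|$.
\item[(R3)] All return domains of $T_j$ are $\kappa$-well inside $T_j$, except possibly two non-central ones. An interval whose first $k$ returns all use these two has length at most $Ce^{-\kappa k}|T_j|$.
\end{enumerate}
Here (R1) follows from Martens' real bounds \cite{M}, in the form of \cite[Theorem 3.2, Lemmas 3.5 and 3.8]{LS}, and (R2) is \cite[Proposition 3.7]{LS}.

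For (R3), if $T_j$ is well inside its parent $T_{j-1}^{m_{j-1}-1}$, use \cite[Lemma 3.5]{LS}. Otherwise the exceptional domains are the two components of $T_j\cap\gamma_{j-1}^{-1}(T_j)$, to which \cite[Lemma 3.12]{LS} applies. Any other return domain either lies in a central interval well inside $T_j$ \cite[Lemma 3.11(v)]{LS}, or has a neighborhood in $T_j$ mapped diffeomorphically onto $T_{j-1}$ \cite[Lemma 3.8]{LS}.

Put $\ell=\ell_j=\log(1/|T_j|)$. \emph{When a level $j$ is under discussion, $L$ denotes a number of the form $C\ell_j^C$, which may change from line to line.} We have $\ell_j\ge\kappa j$. Since $T_{j+1}\supset\Gamma T_j$, Proposition \ref{prop:last} gives $|T_{j+1}^1|\ge e^{-C\ell}$. By (R1), $\psi_j$ has bounded distortion over $T_j$, so
\begin{equation}\label{eq:crude}
e^{-C\ell}|x-c|^{d-1}\le|\gamma_j'(x)|\le e^{C\ell}\qquad(x\in T_j^1).
\end{equation}

Let $a_k$ be the endpoint of $T_j^k$ on the same side of $c$ as $a_0=\gamma_j(\partial T_j^1)$, and let $D_k$ be the interval between $a_k$ and $a_{k+1}$. For $1\le k<m$, $\gamma_j$ maps both components of $T_j^k\setminus T_j^{k+1}$ diffeomorphically onto $D_{k-1}$. Let $\cZ=\bigcup_{k\ge0}F^{-k}(\partial U\cap\R)\cap\R$.

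\begin{lem}\label{lem:cascade}
For large $j$ the following hold.
\begin{enumerate}
\item[(i)] $T_j$ has at most $L$ marked return domains, each of length at least $e^{-L}$.
\item[(ii)] An endpoint of $T_j$, or of one of these domains, is at distance at least $e^{-L}$ from every other point of $\cZ\cup P$.
\item[(iii)] If $T_j\supsetneq J_1\supsetneq\dots\supsetneq J_p$ are copies of $T_j$, then $|J_p|\le e^{L-\kappa\sqrt p}$.
\item[(iv)] $\sum_k|D_k|^{1-\beta}\le C$ for $\beta=\kappa/\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
A disk of fixed size about a real point of $\partial U$ contains no other point of $\cZ\cup P$, so it pulls back univalently. Thus (ii) holds for a point $z$ as soon as $F^k(z)\in\partial U$ and $|DF^k(z)|\le e^L$.

By (R1), the variation of $\log|\gamma_j'|$ on $D_k$, $k\ge 1$, is at most
$$C\frac{|D_{k-1}|}{|T_j|}+C\log\frac{|a_k-c|}{|a_{k+1}-c|}.$$
The sum over $k$ is at most $C\ell$. One component of $T_j^{m-1}\setminus T_j^m$ contains $\gamma_j(T_{j+1}^1)$, so $|D_{m-1}|\ge e^{-C\ell}$ by \eqref{eq:crude}. Hence $|D\gamma_j^m|\le e^{C\ell}$ on $\partial T_{j+1}$. Multiplying over the levels proves (ii) for $\partial T_j$.

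By (R2) and Proposition \ref{prop:last}, $T_j$ has at most $C\ell$ children. So Lemma \ref{lem:return} gives (i). The rest of (ii) follows from \eqref{eq:koebe} and \eqref{eq:crude}.

For (iii), we may assume that no copy of $T_j$ can be inserted in the sequence. The map $J_i\to T_j$ then sends $J_{i+1}$ onto a maximal proper copy $W_i$ in $T_j$. This copy is a non-central return domain or lies in $T_j^1$. If $W_i$ is not exceptional in the sense of (R3), then $|J_{i+1}|\le(1-\kappa)|J_i|$ by the Koebe theorem. Either this happens at least $\sqrt p$ times, or there is a run of at least $\sqrt p-2$ exceptional $W_i$. In the second case use (R3) and \eqref{eq:koebe}.

For (iv), consider $u(x)=\gamma_j(x)-x$. By (R1), it is holomorphic in the complex $\kappa|T_j^1|$-neighborhood of $T_j^1$, where $|u|\le C|T_j|\le e^{C\ell}|T_j^1|$. Its values at the two endpoints of $T_j^1$ differ by $|T_j^1|$. Cartan's minimum modulus lemma \cite[Chapter I]{Le} therefore gives
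$$\big|\{x\in T_j^1:|u(x)|\le s|T_j^1|\}\big|\le Cs^{\kappa/\ell}|T_j^1|\qquad(0<s<1).$$
After decreasing $\kappa$ we get $\int_{T_j^1}|u|^{-\beta}\le C$. For $k\ge1$ we have $|u|\le|D_k|+|D_{k-1}|\le e^{C\ell}|D_k|$ on $D_k$. Hence $|D_k|^{1-\beta}\le C\int_{D_k}|u|^{-\beta}$, and (iv) follows.
\end{proof}

\section{Push forward of quadratic differentials}\label{sec:qd}

The aim of this section is the following estimate.

\begin{prop}\label{prop:rigid}
There is $\theta<1$ with the following property. Let $J\subset N$ be intervals with $\overline N\subset I_n$. Suppose that there is a real point $b\in\cN_n$ such that the orbit of each endpoint of $J$ and $N$ stays in $\cN_n$ either forever or until it hits $b$. Let $\varphi$ be a real inverse branch of an iterate of $F$ on $\overline N$, possibly the identity. Then for $t\in[0,1]$,
$$\Big|\frac d{dt}\log\frac{|h_t\varphi(J)|}{|h_t\varphi(N)|}\Big|\le C\theta^n\Big(1+\log\frac{|h_t\varphi(N)|}{|h_t\varphi(J)|}\Big).$$
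\end{prop}

Fix $t$. The vector field $v=\dot h_t\circ h_t^{-1}$ has $\bar\partial v=\mu_t$, where $\mu_t$ is $F_t$-invariant, compactly supported, bounded by $C$, and zero a.e.\ on $K(F_t)$. For an integrable quadratic differential $\sigma$, write $\|\sigma\|_A=\int_A|\sigma|$ and $\langle\mu_t,\sigma\rangle=\int\mu_t\sigma$. Pushing forward by the dynamics preserves this pairing and does not increase the norm.

\subsection{Cancellation at one level}
Let $X_n^k=F_n^{-k}(V_n)\setminus F_n^{-k-1}(V_n)$ and $\Omega_n=X_n^0\cup X_n^1\cup X_n^2$. For $\sigma$ on $V_n$, put
$$\Theta_n\sigma=\sum_{l\ge0}(F_n^l)_*\sigma\,\Big|_{\Omega_n},\qquad\cE_n\sigma=\Theta_n\sigma\big|_{X_n^0}.$$
Here $(F_n^l)_*$ ignores the part of $\sigma$ outside the domain of $F_n^l$. An $F_n$-orbit meets each $X_n^k$ at most once, so $\|\Theta_n\sigma\|_{X_n^k}\le\|\sigma\|$.

Uniformize $V_n$ by $\D$, preserving the real line and sending $c$ to $0$. The local deck transformation of $F$ at $c$ preserves $V_n$ and becomes multiplication by $\zeta=e^{2\pi i/d}$. Let $W_0\ni0,W_1,\dots$ be the marked return domains. Then $D=\zeta W_1$ is a return domain with $F(D)=F(W_1)$. It does not meet $\R$. Otherwise it would be real-symmetric, so that $\zeta^2W_1=W_1$, contrary to the injectivity of $F$ on $W_1$. Thus $D\subset X_n^0$. Let $\pi:D\to V_n$ be its return map.

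\begin{lem}\label{lem:cancel}
Let $\Theta$ be a quadratic differential on $\Omega_n$, meromorphic in the interior, whose poles are real and lie on a single $F_n$-orbit. Suppose that $\|\Theta\|_{X_n^k}\le1$ for $k=0,1,2$ and that $\|\Theta\|_{X_n^1}\ge1/2$. Then $\sigma=\pi_*(\Theta|_D)$ satisfies $\|\cE_n\sigma\|\le\|\sigma\|-\kappa$.
\end{lem}

\begin{proof}
\emph{Step 1: geometry.} By Proposition \ref{prop:good}, all $W_i$ lie in a disk $\D_r$, where $r<1$ is a constant. There are univalent maps $\varphi_i:\D\to\D_r$ such that $F_n=\varphi_i^{-1}$ on $W_i$ for $i\ge1$, and $F_n(z)=\varphi_0^{-1}(z^d)$ on $W_0$.

Since $\dist(\partial I_n,P)\ge\kappa|I_n|$, the real branches of $F_n$ have bounded distortion, apart from one power map on $W_0$. With Proposition \ref{prop:good}(iii), this shows that each $W_i$ contains a real interval of length at least $\kappa|I_n|$, in the original coordinate, that is mapped into $\bigcup_lW_l$. Its hyperbolic length in $V_n\subset\C\setminus(\R\setminus I_n)$ is bounded below. Hence $|\varphi_i'(0)|\ge\kappa$. By the Koebe theorem there is a constant $\eps>0$ such that
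\begin{equation}\label{eq:ball}
z\in W_i,\ |F_n(z)|\le\tfrac{1+r}2\quad\Longrightarrow\quad B(z,\eps)\subset W_i\ \text{ and }\ |F_n'|\le C\text{ on }B(z,\eps).
\end{equation}
In particular $\D_\eps\subset W_0$, and so $|\varphi_1(0)|\ge\eps$.

\emph{Step 2: $\sigma$ is not small.} There are at most three poles $x_k\in X_n^k$, with $F_n(x_k)=x_{k-1}$. They are simple, because $\Theta$ is integrable. Applying \eqref{eq:ball} at $x_2$ gives $|x_2-x_0|\ge\eps$. If $|x_1-x_0|<(1-r)/2$, then \eqref{eq:ball} applies at $x_1$ and gives $|x_1-x_0|\ge\eps$. If $|x_2-x_1|<\eps$, then $|x_1-x_0|\le C|x_2-x_1|$. So the poles are $\kappa$ apart, and $\varpi(z)=\prod_k(z-x_k)$ satisfies $\int_\D|\varpi|^{-1}\le C$.

The compact set $S=\overline{\D}_r\setminus F_n^{-2}(\D)$ is connected, since we have removed disjoint open disks from a closed disk. It contains $X_n^1$ and $D$. By \eqref{eq:ball}, its $\kappa$-neighborhood lies in $\Omega_n$. Hence $\varpi\Theta$ is holomorphic and bounded by $C$ on a smaller neighborhood of definite size. Also $\sup_S|\varpi\Theta|\ge\kappa$, because $\|\Theta\|_{X_n^1}\ge1/2$.

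Any two points of $S$ are joined by a chain of boundedly many overlapping disks of a fixed small radius centered in $S$. By the three circles theorem, $\sup|\varpi\Theta|\ge\kappa$ on $\zeta\varphi_1(\D_{1/2})$, which contains a disk of definite size centered in $S$. Thus $\sigma$ is holomorphic on $\D$, $\|\sigma\|\le1$, and $\sup_{\D_{1/2}}|\sigma|\ge\kappa$.

\emph{Step 3: cancellation.} Let $\sigma_k=(\varphi_1^k)^*\sigma$, and let
$$\bar\sigma_k(z)=\frac1d\sum_{l=0}^{d-1}\zeta^{2l}\sigma_k(\zeta^lz)$$
be its average over the rotations. The three differentials $\sigma|_{\varphi_1^k(\D_\eps)}$, $\sigma_k|_{\D_\eps}$ and $\bar\sigma_k|_{\D_\eps}$ have the same image under $\cE_n$. Therefore, for every $k\ge0$,
$$\|\sigma\|-\|\cE_n\sigma\|\ge\|\sigma_k\|_{\D_\eps}-\|\bar\sigma_k\|_{\D_\eps}\ge0.$$
The pairs $(\varphi_1,\sigma)$ lie in a compact family. If the lemma failed, we would get a limit pair with $\sigma\not\equiv0$, $\varphi_1$ univalent, $\varphi_1(0)\ne0$, and $\|\sigma_k\|_{\D_\eps}=\|\bar\sigma_k\|_{\D_\eps}$ for all $k$. The triangle inequality defining $\bar\sigma_k$ is then an equality at every point of $\D_\eps$. At $z=0$ this forces $\sigma_k(0)=0$, since $\zeta^2\ne1$. So $\sigma$ vanishes at the distinct points $\varphi_1^k(0)\in\overline{\D}_r$. Hence $\sigma\equiv0$, a contradiction.
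\end{proof}

Define
$$\widehat\cE_n\sigma=(\cE_n\sigma)\big|_{X_n^0\setminus D}+\cE_n\pi_*\big((\cE_n\sigma)|_D\big).$$
This differential is obtained by discarding parts of $\sigma$ that lie over $K(F_n)$ and pushing the rest forward along orbits in $\cN_n$. By Proposition \ref{prop:good}(iv), those orbits avoid $\Omega_{n-1}$. Hence
\begin{equation}\label{eq:transport}
\langle\mu_t,\widehat\cE_n\sigma\rangle=\langle\mu_t,\sigma\rangle,\qquad\Theta_{n-1}\widehat\cE_n\sigma=\Theta_{n-1}\sigma\quad(n\ge2).
\end{equation}

\subsection{Proof of Proposition \ref{prop:rigid}}
We may assume that $n$ is large, since for bounded $n$ the estimate follows from \eqref{eq:var} below, applied to $\varphi(J)$ and $\varphi(N)$. Put $m=\lfloor n/2\rfloor$.

Follow the orbit of $\varphi(N)$ until it reaches $N$. Cut it at the end of its last passage through an unmarked return domain of $V_m$, or at its first landing in $V_m$ if there is no such passage. This gives $\varphi=\varphi^{(1)}\circ\varphi^{(2)}$. An unmarked domain contains no point of $P$, so $\varphi^{(1)}$ extends univalently to $V_m$. The orbits of the endpoints of $N'=\varphi^{(2)}(N)$ and $J'=\varphi^{(2)}(J)$ stay in $\cN_m$ forever or until they hit $b$.

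For $m\le i\le n$, let $\cL_i$ be the landing domain of $V_i$ containing $N'$. For $i>m$, the annulus between $V_i$ and $V_i^+$ pulls back univalently to an annulus around $\cL_i$ inside $\cL_{i-1}$. So $N'$ is surrounded in $V_m$ by an annulus of modulus at least $\kappa n$. For all $|\lambda|<\lambda_0$ we conclude that
\begin{equation}\label{eq:deep}
\operatorname{diam}h_\lambda(N')\le Ce^{-\kappa n}\dist\big(h_\lambda(N'),\partial h_\lambda(V_m)\big).
\end{equation}
By the Koebe theorem, the difference quotients of $h_\lambda\varphi^{(1)}h_\lambda^{-1}$ at the endpoints of $h_\lambda(J')$ and of $h_\lambda(N')$ have ratio $1+O(e^{-\kappa n})$. This ratio is holomorphic in $\lambda$, so its derivative on $[0,1]$ is $O(e^{-\kappa n})$. It therefore suffices to treat $J'$ and $N'$.

Write $J'=(y_1,y_2)$ and $N'=(y_3,y_4)$, at the parameter $t$. The Cauchy formula for $v$ gives
\begin{equation}\label{eq:var}
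\frac d{dt}\log\frac{|J'|}{|N'|}=-\frac1\pi\langle\mu_t,q\rangle,\qquad
q=\frac{dz^2}{(z-y_1)(z-y_2)}-\frac{dz^2}{(z-y_3)(z-y_4)},
\end{equation}
and $\|q\|\le C(1+\log(|N'|/|J'|))$. Far from $N'$ we have $|q|\le C|N'|/|z-y_1|^3$. So $\|q\|_{\C\setminus V_m}\le Ce^{-\kappa n}$ by \eqref{eq:deep}.

For $1\le i<m$ put $\tau_i=\|q\|_{V_i\setminus V_{i+1}}$ and $w_i=\|\widehat\cE_i(q|_{V_i})\|$, and put $w_m=\|q\|$. Let $\Theta=\Theta_i(q|_{V_i})$. By \eqref{eq:transport},
$$\|\Theta\|_{X_i^k}\le w_{i+1}+\tau_i=:\Phi\qquad(k=0,1,2).$$
Each term $(F_i^l)_*q$ is meromorphic on $V_i$, with poles in $P$ and on the orbits of $y_1,\dots,y_4$. Since $\cN_m$ is disjoint from $\Omega_i$, the poles of $\Theta$ in $\Omega_i$ lie on the $F_i$-orbit of the first landing point of $b$.

If $\|\Theta\|_{X_i^1}\ge\Phi/2$, then Lemma \ref{lem:cancel} gives $w_i\le(1-\kappa)\Phi$. Otherwise the identity $\Theta=q+(F_i)_*\Theta$ on $X_i^0$ gives $w_i\le\|\Theta\|_{X_i^0}\le\Phi/2+\tau_i$. In both cases $w_i\le(1-\kappa)w_{i+1}+2\tau_i$. Hence
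$$|\langle\mu_t,q\rangle|\le C\big(w_1+\|q\|_{\C\setminus V_1}\big)\le C(1-\kappa)^{m}\|q\|+Ce^{-\kappa n}.\qed$$

\begin{proof}[Proof of Theorem \ref{thm:univ}]
On $P$, the maps $H$ and $h_1$ differ by a conformal map. Let $h_1[x,y]$ denote the difference quotient of $h_1$. For $x,y,z\in P\cap I_n$ with $y,z\ne x$, apply Proposition \ref{prop:rigid} twice, with $N$ the convex hull of the three points, and integrate over $t$. We get
$$\Big|\log\frac{h_1[x,y]}{h_1[x,z]}\Big|\le C\theta^n\Big(1+\log\frac1{|x-y|}+\log\frac1{|x-z|}\Big).$$
Each set $P\cap I_n\setminus I_{n+1}$ is non-empty, and its points are at distance at least $e^{-Cn}$ from $c$. Taking $x=c$, we see that $\log h_1[c,y]$ has a finite limit as $y\to c$ in $P$. For $y\in I_n\setminus I_{n+1}$ the error is $O(n\theta^n)=O(|y-c|^\alpha)$.

Taking $|x-z|\ge\frac12\operatorname{diam}(P\cap I_n)$ instead, we see that $h_1|_{P\cap I_n}$ and its inverse are H\"older, with exponents that tend to $1$ as $n\to\infty$. The attractor is covered by finitely many diffeomorphic preimages of subsets of $P\cap I_n$, so it has the same dimension as $P\cap I_n$. The same holds for $g$. Hence the two dimensions agree.
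\end{proof}

\section{Proof of the Reduced Main Theorem}\label{sec:proof}

\subsection{Partitions}
The \emph{gaps} of level $j$ are the components of what remains of $T_j$ after the closures of its marked return domains are removed. The \emph{states} of level $j$ are $T_j$ and these gaps. By Lemma \ref{lem:cascade}, there are at most $L$ of them. Each has length at least $e^{-L}$ and satisfies \eqref{eq:koebe} with $r=e^{-L}$.

\begin{lem}\label{lem:partition}
For large $j$, each state $N$ of level $j$ has a finite partition $\cP(N)$, up to endpoints, with the following properties.
\begin{enumerate}
\item[(i)] If $N=T_j$, the pieces are copies of $T_j$, of $T_{j+1}$ and of gaps of level $j$. If $N$ is a gap, they are copies of $T_{j-1}$, of $T_j$ and of gaps of level $j-1$.
\item[(ii)] $\sum_{J\in\cP(N)}|J|^{1-\beta}\le e^L$ for $\beta=\kappa/\ell_j$.
\item[(iii)] The endpoints of $N$ and of the pieces reach $\partial T_{j-1}$ by returns through closures of marked return domains of $T_{j-1}$.
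\end{enumerate}
\end{lem}

\begin{proof}
The non-central marked return domains and the gaps partition $T_j\setminus T_j^1$. Pull back those lying in $D_0$ by $\gamma_j^k$ to both components of $T_j^k\setminus T_j^{k+1}$, for $1\le k<m_j$. Add the piece $T_{j+1}$. This defines $\cP(T_j)$, and (ii) follows from Lemma \ref{lem:cascade}(i) and (iv).

Now let $N$ be a gap of level $j+1$. Then $\gamma_j$ is monotone on $N$. Let $z$ be an endpoint of $\gamma_j(N)$. Either $z\in\partial T_j^{m_j-1}$, and then $z$ is not interior to any piece of $\cP(T_j)$, or $z$ is an endpoint of a marked landing domain $\cL$ of $T_{j+1}$. In the second case $\cL$ contains the image under $\gamma_j$ of a marked return domain of $T_{j+1}$. So $|\cL|\ge e^{-L}$, by Lemma \ref{lem:cascade}(i) and \eqref{eq:crude}.

The orbit of $z$ avoids $T_{j+1}$ and the gaps of level $j$. Hence a piece with $z$ in its interior is a copy of $T_j$, and it contains $\cL$. Replace such a piece by the corresponding copy of $\cP(T_j)$, and repeat. By Lemma \ref{lem:cascade}(iii), this stops after at most $L$ steps. After doing so for both endpoints, $\gamma_j(N)$ is a union of pieces. Pull them back by $\gamma_j|_N$ to obtain $\cP(N)$.

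Each piece of $\cP(N)$ is the image of a piece of $\cP(T_j)$ under one of at most $L$ maps. These maps are $e^L$-Lipschitz by \eqref{eq:koebe} and \eqref{eq:crude}, which gives (ii). Properties (i) and (iii) hold by construction.
\end{proof}

Fix a large $j_0$. Starting from $T_{j_0}$, we build a tree of intervals called \emph{cells}. A cell of \emph{type} $N$ is a copy $\varphi(N)$ of the state $N$. Its \emph{successors} are the cells $\varphi(J)$, $J\in\cP(N)$. We stop at the copies of gaps of level $j_0$. Given $j_1>j_0$, we also stop at the copies of $T_{j_1}$, and we let $E=E_{j_1}$ be the union of these last cells. Put
$$M(J)=|E\cap J|/|J|.$$
If $\varphi(N)$ is a descendant of a cell $\varphi_0(N)$ of the same type, then $\varphi\circ\varphi_0^{-1}$ preserves $1_E$. So we may regard $1_E$ as a function $e$ on each state, with its own tree of descendants.

By Lemma \ref{lem:partition}(i), between two nested cells whose type is the same gap of level $j$ there is a cell of type $T_j$. So Lemma \ref{lem:cascade}(iii) gives, for every state $N$ of level $j$:
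\begin{equation}\label{eq:shrink}
\text{a $p$-th return cell in $N$ has length at most }e^{L-\kappa\sqrt p}.
\end{equation}
Here a \emph{$p$-th return cell} is a descendant of $N$ of type $N$ with exactly $p$ ancestors of that type, counting $N$ itself.

\subsection{Oscillation of the probability of attraction}
The next lemma is a form of Doeblin's regeneration argument.

\begin{lem}\label{lem:doeblin}
Let $\Psi$ be a countable family of $C^2$ embeddings of an interval $Y$ into itself, with disjoint images, such that $|\psi'|\le1/10$ and $|\psi''/\psi'|\le K/|Y|$. Put $Y_0=Y\setminus\bigcup_\psi\psi(Y)$. Let $e:Y\to[0,1]$ be measurable with mean $u$, and suppose that $e\circ\psi=e$ for all $\psi\in\Psi$. If $\rho>0$ and $|\rho'/\rho|\le K/|Y|$, then
$$\int_{Y_0}\rho|e-u|+\sum_\psi\Big|\int_{\psi(Y)}\rho(e-u)\Big|\le C(K)\int_{Y_0}\rho .$$
\end{lem}

\begin{proof}
Let $\eta=|Y_0|/|Y|$. Let $\chi\le1$ be the supremum of $|\int\rho(e-u)|/\int\rho$ over the class of positive $\rho$ with $|\rho'/\rho|\le4K/|Y|$. For such $\rho$, the function $\rho_1=\sum_\psi(\rho\circ\psi)|\psi'|$ satisfies $|\rho_1'|\le2K\rho_1/|Y|$ and $\int\rho_1\le\int\rho$, and
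$$\int_Y\rho(e-u)=\int_{Y_0}\rho(e-u)+\int_Y\rho_1(e-u).$$
Subtract $\frac12\min\rho_1$ from $\rho_1$. The result is still in the class, the last integral is unchanged, and the mass is multiplied by at most $1-e^{-2K}/2$. Therefore $\chi\le e^{4K}\eta+(1-e^{-2K}/2)\chi$, so $\chi\le C(K)\eta$. Now apply this bound to each function $(\rho\circ\psi)|\psi'|$.
\end{proof}

\begin{prop}\label{prop:osc}
Let $J_*$ be a cell, and let $N$ be a state of level $j$ at which the tree does not stop. Then
$$\sum_{N'}\sum_J|J|\,|M(J)-M(N')|\Big(1+\log\frac{|N'|}{|J|}\Big)\le L|J_*|,$$
where $N'$ runs over the cells of type $N$ in the subtree of $J_*$, and $J$ over the successors of $N'$. The bound does not depend on $j_0$, $j_1$ or $t$.
\end{prop}

\begin{proof}
\emph{Step 1: the sum without the logarithmic factor.} Let $r=e^{-L}$ be as in \eqref{eq:koebe}, and let $\eps$ be a small constant. By \eqref{eq:shrink} there is an integer $p\le L$ such that the $p$-th return cells in $N$ have length at most $\eps r$. Partition $N$ into at most $L$ intervals $Y$ with
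$$r/2\le|Y|\le C\big(r+\dist(Y,\partial N)\big),$$
whose endpoints are not interior to any $p$-th return cell. To do so, take a Whitney partition and move each endpoint by at most $\eps r$. By \eqref{eq:koebe}, all inverse branches defined on $N$ satisfy $|\varphi''/\varphi'|\le K/|Y|$ on $Y$, for a constant $K$.

Fix $Y$. Consider the branches $\psi$ for which $\psi(N)\subset Y$ is a $k$-th return cell, with $k$ a positive multiple of $p+1$. Every return cell of such an order lies in $Y$ or is disjoint from it. It follows that the intervals $\psi(Y)$ are nested or disjoint. Let $\Psi$ consist of the branches for which $\psi(Y)$ is maximal. If $\eps$ is small, then $|\psi'|\le1/10$ on $Y$, so Lemma \ref{lem:doeblin} applies.

Let $\varphi_0(N)$ be a cell of type $N$ in the subtree of $J_*$. Consider the images $N'$ under $\varphi_0$ of the $p$-th return cells lying in $Y$, and their successors $J$. Each interval $\varphi_0\psi(Y)$ lies in a single such $J$. So each $J$ is a union of some of these intervals and a subset of $\varphi_0(Y_0)$. Lemma \ref{lem:doeblin} with $\rho=|\varphi_0'|$ gives
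$$\sum_{N'}\sum_J|J|\,|M(J)-M(N')|\le2\sum_{N'}\sum_J\Big|\int_J(1_E-u)\Big|\le C|\varphi_0(Y_0)|.$$

Call the number of proper ancestors of type $N$ of a cell, within the subtree of $J_*$, its generation. The sets $\varphi_0(Y_0)$ are pairwise disjoint when the generation of $\varphi_0(N)$ runs over a residue class modulo $p+1$. Summing over these classes and over $Y$ bounds the contribution of all $N'$ of generation at least $p$ by $L|J_*|$. The remaining $N'$ contribute at most $p|J_*|$.

\emph{Step 2: the total length of the cells $N'$.} By Lemma \ref{lem:cascade}(ii), there is an interval $Z\subset N$ of length $e^{-L}$, adjacent to an endpoint, that contains no point of $\cZ$. Each descendant of $N$ contains $Z$ or is disjoint from it. By \eqref{eq:shrink}, at most $L$ descendants of type $N$ contain $Z$. So, as $N'=\varphi(N)$ varies, the intervals $\varphi(Z)$ cover each point at most $L$ times. Since $|\varphi(Z)|\ge e^{-L}|N'|$ by \eqref{eq:koebe}, we get
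$$\sum_{N'}|N'|\le e^L|J_*|.$$

\emph{Step 3: the logarithmic factor.} Write $N'=\varphi(N)$ and $J=\varphi(J_0)$, with $J_0\in\cP(N)$. By \eqref{eq:koebe}, the ratio $|J|/|N'|$ lies between $e^{-L}|J_0|$ and $e^L|J_0|$. Let $L_1>0$. For the pieces with $|J_0|\ge e^{-L_1}$, the logarithmic factor is at most $L+L_1$, and Step 1 applies. By Lemma \ref{lem:partition}(ii) and Step 2, the other pieces contribute at most $e^{L-\beta L_1/2}|J_*|$ in total. Since $\beta=\kappa/\ell_j$, we can make this less than $|J_*|$ with $L_1$ of the form $C\ell_j^C$.
\end{proof}

\subsection{Completion of the proof}
For a successor $J$ of a cell $N'$, put
$$s(J)=\frac d{dt}\log\frac{|h_t(J)|}{|h_t(N')|}.$$
Suppose that the type of $N'$ has level $j$, and let $n$ be maximal with $\overline{T}_{j-1}\subset I_{n+1}$. By Proposition \ref{prop:good}(i) and $\ell_j\le C\ell_{j-1}$, we have $n\ge\kappa\ell_j$. By Lemma \ref{lem:partition}(iii), Proposition \ref{prop:rigid} applies with $b=F(\partial T_{j-1})$. Hence
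\begin{equation}\label{eq:score}
|s(J)|\le Ce^{-\kappa\ell_j}\Big(1+\log\frac{|N'|}{|J|}\Big).
\end{equation}

For fixed $j_1$ there are finitely many types, the partitions are finite, and the branches have bounded distortion. A stopped cell can be reached from every type. So the total length of the cells of depth $k$ decays exponentially in $k$, uniformly in $t$, and the numbers $s(J)$ are bounded. Thus almost every point lies in a stopped cell, and the series for $M(J_*)$ can be differentiated term by term. This gives
$$|J_*|\frac d{dt}M(J_*)=\sum_{N'}\sum_J|J|\,M(J)\,s(J),$$
where $N'$ runs over the cells in the subtree of $J_*$ that are not stopped, and $J$ over their successors.

The successors of $N'$ partition it, so $\sum_J|J|s(J)=0$. We may therefore replace $M(J)$ by $M(J)-M(N')$. There are at most $L$ states of level $j$. By \eqref{eq:score} and Proposition \ref{prop:osc},
$$\Big|\frac d{dt}M(J_*)\Big|\le\sum_{j\ge j_0}C\ell_j^Ce^{-\kappa\ell_j}.$$
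Since $\ell_j\ge\kappa j$, we can fix $j_0$ so large that the right-hand side is at most $1/4$. This bound holds for every cell $J_*$, every $j_1$ and every $t\in[0,1]$.

Now take $t=0$. Let $K_*$ be the set of points of $T_{j_0}$ that return to $T_{j_0}$ infinitely often, always through marked return domains. Every point with $\omega(x)=P$ eventually enters $K_*$. Since $P$ is a wild attractor, $|K_*|>0$.

A point of $K_*$ lies in no copy of a gap of level $j_0$. So, in the tree that is not stopped from above, almost every point of $K_*$ lies in an infinite nested sequence of cells. These cells shrink to the point, because $f$ has no wandering intervals. By the Lebesgue density theorem there is a cell $J_*$ with $|K_*\cap J_*|\ge|J_*|/2$.

For all large $j_1$, almost every point of $K_*\cap J_*$ lies in $E_{j_1}$. Thus $M(J_*)\ge1/2$ at $t=0$, and consequently $M(J_*)\ge1/4$ at $t=1$. In other words,
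$$|h_1(E_{j_1}\cap J_*)|\ge|h_1(J_*)|/4\qquad\text{for all large }j_1.$$
The sets $E_{j_1}$ decrease. A point in all of them has an $F$-orbit that hits $c$ or accumulates at $c$, so it lies in $K(F)$. Therefore $|K(F_1)\cap\R|\ge|h_1(J_*)|/4>0$. \qed

\end{document}
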